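\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{re}[theorem]{Remark}
\newtheorem{no}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Widths of arbitrary sets and embeddings in spaces of type 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Kolmogorov widths of an arbitrary bounded set in a Banach space of type 2, such as $L_q$ with $2\le q<\infty$, are given by a convex problem, up to constant factors in the error and in the dimension. Two principles follow. Lower estimates by average widths are always sharp for compact sets. If the set is invariant under a compact group, then an invariant subspace together with independent samples of an invariant Gaussian vector is always optimal. We deduce a formula for the widths of all unconditional sets. In the type 2 range it gives the exact order of the Kolmogorov and Gelfand numbers of embeddings of Besov and Triebel-Lizorkin spaces for every admissible weight, limiting cases included. Finally we prove that the widths of the set of translates of any function in $L_q$ are equivalent to its best $k$-term trigonometric approximations.
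\end{abstract}

\section{Introduction}
This paper takes up the work of Zhang and Fang \cite{ZF} on the embeddings $B^{s_1}_{p_1,q_1}(\R^d,w)\hookrightarrow B^{s_2}_{p_2,q_2}(\R^d)$. They found the order of the widths for weights of regular growth and nonlimiting parameters, and asked what happens in the limiting case. Their proofs follow the usual scheme of the subject. The embedding is cut into finite-dimensional blocks, the estimates of Kashin \cite{Ka} and Gluskin \cite{Gl} are applied to each block, and one block supplies the lower bound. The scheme loses precision when many blocks contribute, and it does not apply to sets without block structure. The harder problems have therefore been treated one at a time; see Vasil'eva \cite{Va} for mixed norms, and Malykhin \cite{Ma21,Ma25} and Guo \cite{Guo} for critical smoothness. Even for the univariate class $W_1^1$ the order in $L_q$, $2<q<\infty$, was found only in \cite{Ma25}.

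Here we turn to the question behind these problems: how can the widths of a \emph{general} set be determined, and what do good subspaces look like? We answer it for Kolmogorov widths in spaces of type 2, and by duality for Gelfand numbers. With every bounded set $K$ in such a space $Y$ we associate the value $\rho_k(K,Y)$ of a convex problem and prove that
\[
\rho_k(K,Y)\le d_k(K,Y),\qquad d_{5k}(K,Y)\le 33\,\tau\,\rho_k(K,Y),
\]
where $\tau$ is the type 2 constant. No logarithmic factor is lost. A convex problem can be dualized and symmetrized, and all our other results come from these two operations.

We agree that $Y$ always denotes a separable Banach space over $\K=\R$ or $\mathbb C$, that Hilbert spaces are separable, and that $k,m\in\N$.

The main results are Theorems \ref{T1}, \ref{T2} and \ref{T3}. Their chief consequences are Theorems \ref{T4}, \ref{T5} and \ref{T7}. The tools are classical: the maximal determinant argument of Lewis \cite{Le}, the relation between type 2 and $2$-summing norms (see \cite{TJ}), and the estimate of Pajor and Tomczak-Jaegermann \cite{PT} in the form given by Gordon \cite{Go}. Convex relaxations of widths are well known in Euclidean space \cite{VVYZ,LN}. In the uniform norm, factorization norms control the approximate rank of a matrix when the error is comparable with its entries \cite{LS}. For relative error in $\ell_q$, $q>2$, the algorithm of Woodruff and Yasuda \cite{WY} raises the rank from $k$ to $k^{q/2-2/q+1}$ times logarithmic factors. The new ingredient is the term $UVx$ in \eqref{Delta}, together with Lemma \ref{round}. It makes the relaxation accurate however small the width is compared with the size of the set.

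\begin{no}
We write $B_X$ for the closed unit ball of $X$, $\|\cdot\|_{HS}$ for the Hilbert-Schmidt norm, and $p'$ for the conjugate exponent. The $g_j$ are independent standard Gaussian variables in $\K$, with $\E|g_j|^2=1$.

Sequences are multiplied coordinatewise, $e_i$ are the unit vectors, and $\K^S$ is the space of sequences supported on $S$.

The relation $x_k\preceq y_k$ means $x_k\le Cy_k$ with $C$ independent of $k$, and $x_k\sim y_k$ means that it holds in both directions.
\end{no}

\begin{definition}
Let $K\subset Y$ be bounded, let $\mu$ be a Borel probability measure on $Y$, and let $T:X\to Z$ be a bounded operator. Put
\begin{gather*}
d_k(K,Y)=\inf_{\dim L\le k}\ \sup_{x\in K}\dist(x,L),\qquad
d_k^{\rm avg}(\mu,Y)=\inf_{\dim L\le k}\Big(\int\dist(x,L)^2\,d\mu(x)\Big)^{1/2},\\
d_k(T)=d_k(TB_X,Z),\qquad c_k(T)=\inf_{{\rm codim}\,M\le k}\|T|_M\|,
\end{gather*}
where $L$ and $M$ are closed linear subspaces. These are the \emph{Kolmogorov width}, the \emph{average width}, and the \emph{Kolmogorov} and \emph{Gelfand numbers}.
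\end{definition}

Our index is smaller by one than the index of the corresponding $s$-numbers. For operators between Banach spaces one has, see \cite{Pie},
\begin{equation}\label{dual}
c_k(T)=d_k(T^*).
\end{equation}

Section 2 introduces the convex problem and the function spaces, and states the main results. Section 3 contains the proofs. In Section 4 we evaluate the formulas for diagonal operators, for limiting weights and for the translates of a function.

\section{Widths in spaces of type 2}
\subsection{Spaces of type 2 and the convex problem}
The space $Y$ has \emph{type 2 with constant $\tau$} if $\E\|\sum g_jy_j\|^2\le\tau^2\sum\|y_j\|^2$ for all finite sequences in $Y$. By a \emph{form} on $Y$ we mean a function $Q(y)=\|Vy\|^2$, where $V$ is a bounded operator into a Hilbert space.

\begin{definition}
A set $\Q$ of forms on $Y$ is a \emph{$\tau$-family} if
\begin{enumerate}
\item[(Q1)] $Q(y)\le\|y\|^2$ for all $Q\in\Q$ and $y\in Y$;
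\item[(Q2)] $\Q$ is convex, closed in the topology of pointwise convergence, and contains every form dominated by one of its members;
\item[(Q3)] $\E\|\sum g_jy_j\|^2\le\tau^2\sup_{Q\in\Q}\sum Q(y_j)$ for all finite sequences in $Y$.
\end{enumerate}
\end{definition}

Such a family is compact by Tychonoff's theorem. For $2\le r<\infty$, a \emph{$(2,r)$-lattice} is a Banach function lattice which is $2$-convex and $r$-concave with constants one, see \cite{LT}. For example, $L_q$ is a $(2,q)$-lattice if $2\le q<\infty$. The next statement is essentially known \cite{TJ,LT}; a proof is included in Section 3.

\begin{prop}\label{fam}
{\rm (i)} $Y$ carries a $\tau$-family if and only if it has type 2 with constant $\tau$. One may then take all forms satisfying {\rm (Q1)}.

{\rm (ii)} Let $Y$ be a $(2,r)$-lattice, and let $Z$ be the lattice normed by $\||u|^{1/2}\|_Y^2$. The forms dominated by $\omega(|y|^2)$ for some positive $\omega\in B_{Z^*}$ make up a $\sqrt r$-family, and
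\begin{equation}\label{square}
\sup_{Q\in\Q}\sum Q(y_j)=\Big\|\Big(\sum|y_j|^2\Big)^{1/2}\Big\|_Y^2 .
\end{equation}
\end{prop}

From now on a $\tau$-family $\Q$ on $Y$ is fixed. In a $(2,r)$-lattice we take the one from (ii). For a bounded operator $U$ from a Hilbert space $H$ with orthonormal basis $(h_j)$ into $Y$, put
\[
|U|^2=\sup_{Q\in\Q}\sum_jQ(Uh_j).
\]
If $Q=\|V\cdot\|^2$, the sum equals $\|VU\|_{HS}^2$, so it does not depend on the basis.

\begin{definition}
A \emph{$k$-pair} $\pi=(U,V)$ consists of bounded operators $U:H\to Y$ and $V:Y\to H$ such that $|U|^2\le k$ and $\|V\cdot\|^2\in\Q$. We put
\begin{equation}\label{Delta}
\Delta_\pi(x)=\inf\big\{\max(\|z\|_Y,\|h\|_H):\ x=UVx+z+Uh\big\}
\end{equation}
and, with the infimum taken over all $k$-pairs,
\[
\rho_k(K,Y)=\inf_\pi\ \sup_{x\in K}\Delta_\pi(x).
\]
\end{definition}

\begin{re}
Put $P=UV$ and $C(y^*)=\|U^*y^*\|^2$. The number $\Delta_\pi(x)$ is a quotient norm of $x-Px$. By the Hahn-Banach theorem, $\Delta_\pi(x)\le\eps$ if and only if
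\begin{equation}\label{HB}
|\langle x-Px,y^*\rangle|\le\eps\big(\|y^*\|+C(y^*)^{1/2}\big)\qquad\text{for all }y^*\in Y^*.
\end{equation}
This condition is convex in $(P,C)$, and the couples $(P,C)$ arising from $k$-pairs form a convex set by Lemma \ref{mix}. Thus $\rho_k$ is the threshold in $\eps$ of a convex feasibility problem. For real $\ell_q^N$, $2\le q<\infty$, the admissible couples are exactly the $N\times N$ matrices satisfying, for some $\omega\in\R^N$,
\[
\begin{pmatrix}C&P\\P^T&\diag\omega\end{pmatrix}\ \text{is positive semidefinite},\qquad
\|(C_{ii})\|_{q/2}\le k,\qquad \|\omega\|_{(q/2)'}\le1 .
\]
\end{re}

\subsection{Weighted function spaces and sequence spaces}
A positive smooth function $w$ on $\R^d$ is an \emph{admissible weight} if $|D^\gamma w|\le c_\gamma w$ for each multi-index $\gamma$, and $w(x)\le c\,w(y)(1+|x-y|)^a$ for some $c,a\ge0$. This is the class $\mathcal W_1$ of \cite{ZF}. Let $A$ stand for $B$ or $F$, with $p<\infty$ in the second case. The space $A^s_{p,q}(\R^d,w)$ has the quasi-norm $\|wf\,|\,A^s_{p,q}(\R^d)\|$.

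Let $(\psi_i)_{i\in I}$ be an orthonormal basis of sufficiently smooth Daubechies wavelets. Each index $i$ has a level $j_i\ge0$ and a dyadic cube $R_i$ of side $2^{-j_i}$ with corner $t_i$. Every dyadic cube of side at most one carries between $1$ and $2^d$ indices. Define
\[
\|x\|_{b_{p,q}}=\Big(\sum_{j\ge0}\Big(\sum_{j_i=j}|x_i|^p\Big)^{q/p}\Big)^{1/q},\qquad
\|x\|_{f_{p,q}}=\Big\|\Big(\sum_i\big(|x_i|\,|R_i|^{-1/p}\one_{R_i}\big)^q\Big)^{1/q}\Big\|_{L_p},
\]
with the usual changes for infinite exponents, and let $a_{p,q}$ be the space corresponding to $A$. The unit vectors have norm one. For $1\le p,q<\infty$ these lattices are $\min(p,q)$-convex and $\max(p,q)$-concave with constants one, by Minkowski's inequality. We quote the following from Haroske and Triebel \cite{HT}.

\begin{prop}\label{wav}
For $s\in\R$, $0<p,q\le\infty$ and admissible $w$, the map
$f\mapsto\big(2^{j_i(s+d/2-d/p)}w(t_i)\langle f,\psi_i\rangle\big)_i$
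is an isomorphism of $A^s_{p,q}(\R^d,w)$ onto $a_{p,q}$.
\end{prop}

Hence a continuous embedding
\begin{equation}\label{emb}
{\rm id}:A^{s_1}_{p_1,q_1}(\R^d,w)\hookrightarrow A^{s_2}_{p_2,q_2}(\R^d),
\end{equation}
where each $A$ may be $B$ or $F$, is equivalent to the diagonal operator $D_\lambda:x\mapsto\lambda x$ from $X_1=a_{p_1,q_1}$ to $X_2=a_{p_2,q_2}$, with
\begin{equation}\label{lam}
\lambda_i=\frac{2^{-j_i\delta}}{w(t_i)},\qquad \delta=s_1-s_2-d\Big(\frac1{p_1}-\frac1{p_2}\Big).
\end{equation}
We write $X^\times$ for the K\"othe dual of a sequence lattice $X$.

\subsection{Main assertions}
Put $C_{k,m}=1+32\,\tau\sqrt{k/m}$.

\begin{theorem}\label{T1}
For every bounded set $K\subset Y$,
\[
\rho_k(K,Y)\le d_k(K,Y)\qquad\text{and}\qquad d_{4k+m}(K,Y)\le C_{k,m}\,\rho_k(K,Y).
\]
\end{theorem}

The next theorem says that subspaces can be averaged, and that averaging over the set loses nothing in lower estimates.

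\begin{theorem}\label{T2}
{\rm (i)} Let $L_1,\dots,L_n\subset Y$ be subspaces of dimension at most $k$, and let $\alpha_s\ge0$, $\sum\alpha_s=1$. There is a subspace $E$ with $\dim E\le4k+m$ such that
\[
\dist(x,E)\le C_{k,m}\Big(\sum_s\alpha_s\dist(x,L_s)^2\Big)^{1/2}\qquad\text{for all }x\in Y.
\]
{\rm (ii)} If $K\subset Y$ is compact and $\mu$ runs over the probability measures on $K$, then
\[
C_{k,m}^{-1}\,d_{4k+m}(K,Y)\le\sup_\mu d_k^{\rm avg}(\mu,Y)\le d_k(K,Y).
\]
\end{theorem}

A \emph{group of symmetries} is a compact metrizable group $G$ acting continuously on $Y$ by linear isometries which preserve $\Q$. The last requirement is automatic for the family in Proposition \ref{fam}(i). An operator $U:H\to Y$ is \emph{equivariant} if it intertwines this action with a unitary action on $H$ (orthogonal, if $\K=\R$).

\begin{theorem}\label{T3}
Let the bounded set $K\subset Y$ be invariant under a group of symmetries, and let $\eps>d_k(K,Y)$. There are an invariant subspace $E_0$ with $\dim E_0\le4k$ and an equivariant operator $U$ with $|U|^2\le k$ such that
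\begin{equation}\label{incl}
K\subset E_0+\eps B_Y+4\eps\,UB_H .
\end{equation}
The Gaussian vector $\xi=\sum g_jUh_j$ has an invariant distribution. If $\xi_1,\dots,\xi_m$ are independent copies of $\xi$, then with probability at least $1-e^{-m/8}$,
\[
\sup_{x\in K}\dist\big(x,\,E_0+\spn\{\xi_1,\dots,\xi_m\}\big)\le C_{k,m}\,\eps .
\]
\end{theorem}

\begin{re}
Suppose that $Y=\R^N$, that $G\subset O(N)$ acts irreducibly, and that $4k<N$. Then $E_0=\{0\}$ and the covariance of $\xi$ is scalar. So a uniformly distributed subspace of dimension $m\le N$ approximates $K$ within $C_{k,m}d_k(K,Y)$ with probability at least $1-e^{-m/8}$. This holds for every invariant set, whether or not its widths are known.
\end{re}

A set of sequences is \emph{unconditional} if it is invariant under changes of signs. For such sets the two objects in \eqref{incl} reduce to a set of indices and one sequence.

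\begin{definition}
Let $Y$ be a $(2,r)$-lattice of sequences whose unit vectors have norm one and span a dense subspace. For $K\subset Y$, let $\kappa_k(K,Y)$ be the infimum of all $\eps>0$ for which there are a set $S$ and a sequence $v\ge0$ with
\begin{equation}\label{kappa}
|S|\le k,\qquad\|v\|_Y\le\sqrt k,\qquad K\subset\K^S+\eps B_Y+\eps\,vB_{\ell_2}.
\end{equation}
\end{definition}

\begin{theorem}\label{T4}
For every bounded unconditional set $K$ in such a lattice,
\[
\kappa_{4k}(K,Y)\le2\,d_k(K,Y)\qquad\text{and}\qquad d_{2k}(K,Y)\le(1+8\sqrt r)\,\kappa_k(K,Y).
\]
\end{theorem}

For function spaces the change of index disappears, with no assumption on the growth or the shape of an admissible weight.

\begin{theorem}\label{T5}
Let $w$ be any admissible weight for which \eqref{emb} is continuous, let $\lambda$ be given by \eqref{lam}, and let $k\ge2$.
\begin{enumerate}
\item[{\rm (i)}] If $0<p_1,q_1\le\infty$ and $2\le p_2,q_2<\infty$, then $d_k({\rm id})\sim\kappa_k(\lambda B_{X_1},X_2)$.
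\item[{\rm (ii)}] If $1<p_1,q_1\le2$ and $1\le p_2,q_2\le\infty$, then $c_k({\rm id})\sim\kappa_k(\lambda B_{X_2^\times},X_1^\times)$.
\end{enumerate}
In both cases $\kappa_{2k}\sim\kappa_k$.
\end{theorem}

\begin{re}
The proofs are given in Subsection \ref{proofs}. By \eqref{dual}, Theorems \ref{T1}--\ref{T3} also describe the Gelfand numbers of every operator from $X$ into a Banach space, provided that $X^*$ is separable and of type 2. The vectors $\xi_i$ are then independent Gaussian measurements.
\end{re}

\section{Widths and $k$-pairs}
\subsection{From subspaces to $k$-pairs and back}

\begin{proof}[Proof of Proposition \ref{fam}]
(i) Conditions (Q1) and (Q3) imply type 2. Conversely, the set of all forms satisfying (Q1) has property (Q2), and we check (Q3). Fix $(y_j)$ and $t>0$ with $\tau^2t<\E\|\sum g_jy_j\|^2$.

First let $\dim Y<\infty$, and write vectors as columns. Let $\mathcal D$ be the closed convex set of Hermitian matrices dominated by a convex combination of matrices $z\bar z^T$, $z\in B_Y$. Put $C=\sum y_j\bar y_j^T$. If $C/t\in\mathcal D$, then $C\le\sum z_i\bar z_i^T$ with $\sum\|z_i\|^2\le t$. In that case $\sum g_iz_i$ is distributed as $\sum g_jy_j$ plus an independent centred Gaussian vector. Jensen's inequality and type 2 then give $\E\|\sum g_jy_j\|^2\le\tau^2t$, a contradiction. Hence there is a Hermitian $W$ with $\tr(WD)\le1$ on $\mathcal D$ and $\tr(WC)>t$. It is positive semidefinite, because $\mathcal D$ contains all negative semidefinite matrices. So $Q(y)=\bar y^TWy$ satisfies (Q1) and $\sum Q(y_j)>t$.

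In general we do this in every finite-dimensional subspace containing the $y_j$ and take a pointwise cluster point of the resulting net of forms.

(ii) The positive part of $B_{Z^*}$ is convex and weak$^*$ compact, and it norms the positive elements of $Z$. This gives (Q1), (Q2) and \eqref{square}. For $\xi=\sum g_jy_j$, $r$-concavity yields
\[
(\E\|\xi\|^r)^{1/r}\le\big\|(\E|\xi|^r)^{1/r}\big\|\le\sqrt r\,\Big\|\Big(\sum|y_j|^2\Big)^{1/2}\Big\|,
\]
which implies (Q3).
\end{proof}

The first lemma is the argument of Lewis \cite{Le}, applied to the family $\Q$.

\begin{lemma}\label{lewis}
For every subspace $L$ with $\dim L\le k$ there is a $k$-pair $\pi$, with $H=\K^k$, such that $\Delta_\pi(x)\le\dist(x,L)$ for all $x\in Y$.
\end{lemma}

\begin{proof}
Let $n=\dim L$. If $n=0$, take $U=0$ and $V=0$. Otherwise, by (Q3), each $y\ne0$ satisfies $Q(y)>0$ for some $Q\in\Q$. An average of finitely many members of $\Q$ is therefore positive definite on $L$. By compactness we may choose $Q_0=\|V_0\cdot\|^2\in\Q$ maximizing the Gram determinant of a fixed basis of $L$, and the maximum is positive.

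Let $u_1,\dots,u_n$ be a $Q_0$-orthonormal basis of $L$. Define
\[
Ua=\sum_{j\le n}a_ju_j,\qquad Vy=\big(\langle V_0y,V_0u_1\rangle,\dots,\langle V_0y,V_0u_n\rangle,0,\dots,0\big).
\]
Bessel's inequality gives $\|V\cdot\|^2\le Q_0$, so $\|V\cdot\|^2\in\Q$. Let $M$ be the Gram matrix of $(u_j)$ for some $Q\in\Q$. By convexity and maximality, $\det((1-t)I+tM)\le1$ for $0\le t\le1$. Differentiation at $t=0$ gives $\sum Q(u_j)=\tr M\le n$. Thus $|U|^2\le k$.

Finally, $UV$ is the identity on $L$. If $x-z\in L$, then $x=UVx+z-UVz$ and $\|Vz\|\le\|z\|$. Hence $\Delta_\pi(x)\le\|z\|$.
\end{proof}

Unlike subspaces, pairs can be mixed without increasing $k$.

\begin{lemma}\label{mix}
Let $\Omega$ be a compact metric space with a probability measure $ds$. Let $\pi_s=(U_s,V_s)$, $s\in\Omega$, be $k$-pairs on a common Hilbert space $H'$, such that $s\mapsto U_s$ and all maps $s\mapsto V_sy$ are norm continuous. On $H=L_2(\Omega;H')$ put
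\[
Uh=\int U_sh(s)\,ds,\qquad (Vy)(s)=V_sy .
\]
Then $\pi=(U,V)$ is a $k$-pair, and
\begin{equation}\label{lin}
UVy=\int U_sV_sy\,ds,\qquad\|U^*y^*\|^2=\int\|U_s^*y^*\|^2ds .
\end{equation}
If $\Delta_{\pi_s}(x)\le\varphi(s)$ with $\varphi$ continuous, then $\Delta_\pi(x)\le\|\varphi\|_{L_2(\Omega)}$.
\end{lemma}

\begin{proof}
The identities \eqref{lin} follow from the definitions. The form $\|V\cdot\|^2=\int\|V_s\cdot\|^2ds$ lies in $\Q$, since $\Q$ is closed and convex. Let $\|W\cdot\|^2\in\Q$. The adjoint of $WU$ sends a vector $e$ to the function $s\mapsto(WU_s)^*e$. Therefore
\[
\|WU\|_{HS}^2=\int\|WU_s\|_{HS}^2\,ds\le k .
\]
By \eqref{HB}, \eqref{lin} and the Cauchy-Schwarz inequality,
\[
|\langle x-UVx,y^*\rangle|\le\int\varphi(s)\big(\|y^*\|+\|U_s^*y^*\|\big)ds
\le\|\varphi\|_{L_2(\Omega)}\big(\|y^*\|+\|U^*y^*\|\big).
\]
A second use of \eqref{HB} ends the proof.
\end{proof}

The representation in \eqref{Delta} contains the vector $Vx$, which may be arbitrarily large. The key point is that it can be large in at most $4k$ directions, and that these do not depend on $x$.

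\begin{lemma}\label{round}
For every $k$-pair $\pi=(U,V)$ there is a subspace $E_0$ with $\dim E_0\le4k$ such that, for all $x\in Y$ and $\eps>0$,
\[
\Delta_\pi(x)<\eps\quad\Longrightarrow\quad x\in E_0+\eps B_Y+4\eps\,UB_H .
\]
If $U$ and $V$ intertwine a group action on $Y$ with a unitary action on $H$, then $E_0$ is invariant.
\end{lemma}

\begin{proof}
The operator $A=VU$ on $H$ satisfies $\|A\|_{HS}^2\le|U|^2\le k$. Let $H_0$ be the spectral subspace of $(I-A)^*(I-A)$ for the interval $[0,1/4]$. A unit vector $e\in H_0$ satisfies $\|e-Ae\|\le1/2$, hence $\|Ae\|\ge1/2$. It follows that $\dim H_0\le4k$. Put $E_0=UH_0$.

Let $x=UVx+z+Uh$ with $\|z\|,\|h\|\le\eps$, and put $u=Vx+h$. Then $x=z+Uu$. Applying $V$ gives $u-h=Vz+Au$, that is,
\[
(I-A)u=Vz+h,\qquad\text{so}\qquad\|(I-A)u\|\le2\eps .
\]
Write $u=u_0+u_1$ with $u_0\in H_0$ and $u_1\perp H_0$. The spectral theorem gives $\|u_1\|\le2\|(I-A)u\|\le4\eps$. Thus $x=Uu_0+z+Uu_1$ is the required decomposition.

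Under the last assumption $A$ commutes with the unitary action. Then so does $A^*$, and hence $H_0$ and $E_0$ are invariant.
\end{proof}

The next lemma is the dual form of the estimate in \cite{PT}. We derive it from Gordon's theorem \cite{Go}, which together with Gaussian concentration reads as follows. Let $\Sigma$ be a finite set of unit vectors in a real Hilbert space, and let $\gamma_1,\dots,\gamma_m$ be independent isonormal Gaussian processes. If $\E\sup_\Sigma\gamma_1\le\ell$ and $t>0$, then
\begin{equation}\label{gordon}
\mathbb P\Big\{\inf_{h\in\Sigma}\Big(\sum_{i\le m}\gamma_i(h)^2\Big)^{1/2}<\frac m{\sqrt{m+1}}-\ell-t\Big\}\le e^{-t^2/2}.
\end{equation}
By a monotone limit this also holds for countable $\Sigma$.

\begin{lemma}\label{gauss}
If $|U|^2\le k$, then $\xi=\sum g_jUh_j$ converges almost surely. For independent copies $\xi_i$ of $\xi$, with probability at least $1-e^{-m/8}$,
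\[
\sup_{h\in B_H}\dist\big(Uh,\spn\{\xi_1,\dots,\xi_m\}\big)\le8\tau\sqrt{k/m}.
\]
\end{lemma}

\begin{proof}
By (Q3) the partial sums have second moments at most $\tau^2k$. A space of type 2 does not contain $c_0$. So the series converges by the theorem of Hoffmann-J{\o}rgensen and Kwapie\'n \cite[Chapter 9]{LTa}, and $\E\|\xi\|\le\tau\sqrt k$. If $\K=\mathbb C$, we regard $H$ and $Y$ as real spaces. This replaces $\xi$ by $\sqrt2\,\xi$ and can only increase the distance to the span. Thus we may assume that $\K=\R$ and $\E\|\xi\|\le\tau\sqrt{2k}$.

Put $\varrho=8\tau\sqrt{k/m}$ and $D=\{y^*\in B_{Y^*}:\|U^*y^*\|=\varrho\}$. Let $D_0$ be a countable weak$^*$ dense subset of $D$. Apply \eqref{gordon} with
\[
\Sigma=\varrho^{-1}U^*D_0,\qquad\gamma_i(U^*y^*)=\langle\xi_i,y^*\rangle,\qquad\ell=\sqrt{2m}/8,\qquad t=\sqrt m/2 .
\]
Here $m/\sqrt{m+1}\ge\sqrt{m/2}>\ell+t$. So with probability at least $1-e^{-m/8}$ the function $\sum_i\langle\xi_i,y^*\rangle^2$ is bounded away from zero on $D_0$, and by weak$^*$ continuity on $D$. By homogeneity, every $y^*\in B_{Y^*}$ annihilating all the $\xi_i$ then satisfies $\|U^*y^*\|<\varrho$. The Hahn-Banach theorem gives the assertion.
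\end{proof}

Lemmas \ref{round} and \ref{gauss} together yield the following.

\begin{prop}\label{back}
For every $k$-pair $\pi$ there is a subspace $E$ with $\dim E\le4k+m$ such that $\dist(x,E)\le C_{k,m}\Delta_\pi(x)$ for all $x\in Y$.
\end{prop}

\begin{prop}\label{sym}
Let $G$ be a group of symmetries with normalized Haar measure $ds$, and let $\dim L\le k$. There are an invariant subspace $E_0$ with $\dim E_0\le4k$ and an equivariant operator $U$ with $|U|^2\le k$ such that
\[
\int_G\dist(sx,L)^2\,ds<\eps^2\quad\Longrightarrow\quad x\in E_0+\eps B_Y+4\eps\,UB_H .
\]
\end{prop}

\begin{proof}
Let $(U',V')$ be the pair given by Lemma \ref{lewis}. Since $G$ preserves $\Q$, each $\pi_s=(sU',V's^{-1})$ is a $k$-pair, and $\Delta_{\pi_s}(x)\le\dist(s^{-1}x,L)$. Let $\pi=(U,V)$ be their mixture from Lemma \ref{mix}. Haar measure is invariant under inversion, so $\Delta_\pi(x)<\eps$ for the vectors in question. The group acts unitarily on $L_2(G;\K^k)$ by $(th)(s)=h(t^{-1}s)$, and
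\[
U(th)=\int sU'h(t^{-1}s)\,ds=t\,Uh,\qquad V(ty)(s)=V's^{-1}ty=(Vy)(t^{-1}s).
\]
It remains to apply Lemma \ref{round}.
\end{proof}

\subsection{Proofs of main assertions}\label{proofs}

\begin{proof}[Proof of Theorem \ref{T1}]
The first inequality follows from Lemma \ref{lewis}, and the second from Proposition \ref{back}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For (i), apply Lemma \ref{lewis} to each $L_s$, mix the pairs with weights $\alpha_s$ by Lemma \ref{mix}, and use Proposition \ref{back}.

In (ii) only the left inequality needs proof. Let $\eps>\sup_\mu d_k^{\rm avg}(\mu,Y)$. In the real space $C(K)$, consider the convex hull of the functions $\dist(\cdot,L)^2$, $\dim L\le k$. Suppose it misses the open convex set $\{\varphi:\max\varphi<\eps^2\}$. A separating functional is bounded above on this set, hence positive. After normalization it is a probability measure $\mu$ with $\int\dist(x,L)^2d\mu\ge\eps^2$ for every $L$, contrary to the choice of $\eps$. So some convex combination satisfies $\sum\alpha_s\dist(x,L_s)^2<\eps^2$ on $K$, and (i) applies.
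\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $L$ with $\dim L\le k$ and $\sup_K\dist(x,L)<\eps$. As $K$ is invariant, Proposition \ref{sym} gives \eqref{incl}. The covariance $\|U^*y^*\|^2$ of $\xi$ is invariant because $U$ is equivariant. The last assertion follows from Lemma \ref{gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
{\tt Step 1.} The estimate from above. Assume \eqref{kappa}. The operator $h\mapsto vh$ from $\ell_2$ to $Y$ has $|U|=\|v\|_Y$ by \eqref{square}. Lemma \ref{gauss} with $m=k$ gives $d_{2k}(K,Y)\le(1+8\sqrt r)\eps$.

{\tt Step 2.} The estimate from below. The changes of signs form a group of symmetries, so we have \eqref{incl} for any $\eps>d_k(K,Y)$. If $x\in E_0$ and $x_i\ne0$, then changing the $i$th sign shows that $e_i\in E_0$. Hence $E_0=\K^S$ with $|S|\le4k$.

Write $(Uh)_i=\langle h,u_i\rangle$ and put $v_i=\|u_i\|$. By equivariance, the nonzero $u_i$ are joint eigenvectors of a unitary action with distinct characters. They are therefore orthogonal, and Bessel's inequality gives $UB_H\subset vB_{\ell_2}$. Since $v_i^2=\sum_j|(Uh_j)_i|^2$, formula \eqref{square} gives $\|v\one_J\|_Y\le\sqrt k$ for every finite $J$. By $r$-concavity the series $\sum v_ie_i$ converges, so $\|v\|_Y\le\sqrt k$. Thus \eqref{kappa} holds with $4k$, $2v$, $2\eps$ in place of $k$, $v$, $\eps$.
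\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
{\tt Step 1.} Reduction. Put $(X,Y)=(X_1,X_2)$ in case (i) and $(X,Y)=(X_2^\times,X_1^\times)$ in case (ii), and let $K=\lambda B_X$. In case (ii) the space $X_1$ is reflexive, $X_1^*=X_1^\times$, and $D_\lambda^*B_{X_2^*}=K$. In both cases $Y$ is a lattice as in Theorem \ref{T4}; in (ii) this follows from the duality between convexity and concavity \cite[1.d.4]{LT}. By Proposition \ref{wav} and \eqref{dual}, the numbers to be estimated are equivalent to $d_k(K,Y)$.

{\tt Step 2.} We show that $\kappa_k\preceq\kappa_{2k}$. A dyadic cube has $4^d\ge2\cdot2^d$ subcubes two levels below it. So there are injections $\iota_1,\iota_2:I\to I$ with disjoint ranges such that
\[
R_{\iota_a(i)}\subset R_i,\qquad j_{\iota_a(i)}=j_i+2\qquad(a=1,2).
\]
By admissibility, $\lambda_{\iota_a(i)}\sim\lambda_i$ uniformly in $i$. Moving each coordinate $i$ to the position $\iota_a(i)$ is an isometry on $b_{p,q}$. It is an isomorphic embedding on $f_{p,q}$, because replacing the cubes by subsets of proportional measure gives an equivalent quasi-norm \cite[Proposition 2.7]{FJ}. So this map and its left inverse $(T_ax)_i=x_{\iota_a(i)}$ are bounded on $X_1$ and $X_2$. They are transposes of each other, hence in case (ii) they are also bounded on the K\"othe duals. It follows that $K\subset C\,T_aK$.

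Let $S,v,\eps$ satisfy \eqref{kappa} with $2k$ in place of $k$. For one value of $a$ the set $S'=\iota_a^{-1}(S)$ has at most $k$ elements. Applying $T_a$ gives
\[
K\subset\K^{S'}+C\eps B_Y+C\eps\,(T_av)B_{\ell_2},\qquad\|T_av\|_Y\le C\sqrt k .
\]
After rescaling $T_av$ we obtain $\kappa_k\le C'\eps$, as claimed.

{\tt Step 3.} The sequence $\kappa_k$ is non-increasing. By Theorem \ref{T4} and Step 2,
\[
\kappa_k\preceq\kappa_{4k}\preceq d_k(K,Y)\preceq\kappa_{\lfloor k/2\rfloor}\preceq\kappa_k\qquad(k\ge2).\qedhere
\]
\end{proof}

\section{Widths for sets of typical types}
\subsection{Diagonal operators}
For $1\le q\le p$ the widths of $D_\lambda:\ell_p\to\ell_q$ are classical \cite{Pie}. For $p<q$ they have been studied mainly for diagonals of regular decay, see \cite{HPS} and the references there. In general they are given by one moving average.

\begin{theorem}\label{T6}
Let $0<p<q$, $2\le q<\infty$ and $\lambda_1\ge\lambda_2\ge\dots\ge0$. Put $\theta=1$ if $p\le2$, and $\theta=\frac{1/p-1/q}{1/2-1/q}$ if $p>2$. Let $N_k=\lceil k^{q/2}\rceil$ and
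\[
\Lambda_k=\Big(\frac1{N_k}\sum_{i=k+1}^{k+N_k}\lambda_i^{q/\theta}\Big)^{\theta/q}.
\]
Then $D_\lambda:\ell_p\to\ell_q$ satisfies $\Lambda_{8k}\le16\,d_k(D_\lambda)$ and $d_{2k}(D_\lambda)\le2(1+8\sqrt q)\Lambda_k$.
\end{theorem}

\begin{proof}
Write $\kappa_k=\kappa_k(\lambda B_{\ell_p},\ell_q)$. By Theorem \ref{T4} it suffices to prove
\begin{equation}\label{kL}
\kappa_k\le2\Lambda_k,\qquad\Lambda_{2k}\le8\kappa_k .
\end{equation}

{\tt Step 1.} For the first inequality we may replace $p$ by $\max(p,2)$, so that $1/p=\theta/2+(1-\theta)/q$. Let $\eps>2\Lambda_k$ and $S=\{1,\dots,k\}$. Put $v_i=(\lambda_i/\eps)^{1/\theta}$ for $k<i\le k+N_k$, and $v_i=0$ otherwise. Then $\|v\|_q^q\le N_k/2\le k^{q/2}$. For $x\in B_{\ell_p}$ and $i>k$ we have
\[
\lambda_i|x_i|\le\eps\,v_i|x_i|^{p/2}+\eps\,|x_i|^{p/q}.
\]
For $i\le k+N_k$ this is the inequality between weighted geometric and arithmetic means. For larger $i$ it holds because $\lambda_i\le\eps$. This proves \eqref{kappa}.

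{\tt Step 2.} Let $S,v,\eps$ satisfy \eqref{kappa}, and put
\[
J=\{i\notin S:\lambda_i>4\eps\max(1,v_i)^\theta\}.
\]
We claim that $|J|\le k$. Testing \eqref{kappa} on $\lambda_ie_i$ gives $\lambda_i\le\eps(1+v_i)$ for $i\notin S$, so $J$ is empty if $p\le2$. Let $p>2$ and $\mu_i=\max(1,v_i)^{-2q/(q-2)}$. Then $\lambda_i>4\eps\mu_i^{1/q-1/p}$ on $J$. If $\sum_J\mu_i>1$, choose a finite $J'\subset J$ with $t=\sum_{J'}\mu_i\in[1,2]$. For $x=(\mu/t)^{1/p}\one_{J'}\in B_{\ell_p}$ and $y=\mu^{1/q'}\one_{J'}$ we obtain the contradiction
\[
4\eps\le4\eps t^{1-1/p}<\langle\lambda x,y\rangle\le\eps\big(\|y\|_{q'}+\|vy\|_2\big)\le\eps\big(t^{1/q'}+t^{1/2}\big)\le4\eps .
\]
So $\sum_J\mu_i\le1$. Then either $|J|\le1$, or $v_i>1$ on $J$. In the second case H\"older's inequality gives $|J|=\sum_Jv_i^2\mu_i^{1-2/q}\le\|v\|_q^2\le k$.

Outside $S\cup J$ we have $\lambda_i^{q/\theta}\le(4\eps)^{q/\theta}(1+v_i^q)$. At least $N_{2k}$ of the first $2k+N_{2k}$ indices lie outside $S\cup J$. By monotonicity,
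\[
N_{2k}\Lambda_{2k}^{q/\theta}\le(4\eps)^{q/\theta}\big(N_{2k}+k^{q/2}\big),
\]
and hence $\Lambda_{2k}\le8\eps$.
\end{proof}

\begin{re}
The sequence $\Lambda_k$ is non-increasing. So \eqref{kL} and Theorem \ref{T5} give $d_k({\rm id})\sim\Lambda_k$ for every admissible weight for which \eqref{emb} is compact, provided that $q_1=p_1<p_2=q_2$ and $2\le p_2<\infty$. Here $\Lambda_k$ is formed from the decreasing rearrangement of \eqref{lam}, with $(p,q)=(p_1,p_2)$.
\end{re}

\subsection{General weights and the limiting case}
When the exponents are separated by $2$, only one norm has to be computed. Put
\[
\eta_k(\lambda,Y)=\inf\Big\{\eps>0:\ \big\|\lambda\one_{\{\lambda>\eps\}\setminus S}\big\|_Y\le\eps\sqrt k\ \text{ for some }S\text{ with }|S|\le k\Big\}.
\]

\begin{cor}\label{sep}
In the setting of Theorem \ref{T5}, let $p_1,q_1\le2\le p_2,q_2$. Then
\[
d_k({\rm id})\sim\eta_k(\lambda,X_2)\ \text{ if }p_2,q_2<\infty,\qquad
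c_k({\rm id})\sim\eta_k(\lambda,X_1^\times)\ \text{ if }p_1,q_1>1 .
\]
\end{cor}

\begin{proof}
Let $K,Y$ be as in the proof of Theorem \ref{T5}. Then $\lambda_ie_i\in K\subset\lambda B_{\ell_2}$ and $B_{\ell_2}\subset B_Y$. The choice $v=\eps^{-1}\lambda\one_{\{\lambda>\eps\}\setminus S}$ shows that $\kappa_k\le\eta_k$. Conversely, \eqref{kappa} implies $\lambda_i\le\eps(1+v_i)$ for $i\notin S$. Hence $\lambda_i\le2\eps v_i$ on $\{\lambda>2\eps\}\setminus S$, and $\eta_k\le2\kappa_k$.
\end{proof}

The question in \cite{ZF} concerns weights $(1+|x|^2)^{\alpha/2}\psi(|x|)$ with $\alpha=\delta$ and $\psi$ slowly varying. Within their range of exponents, Theorem \ref{T5} and Corollary \ref{sep} cover this case. We work out an example in which the smoothness is critical as well. It shows the dependence on the fine index anticipated in \cite{ZF}.

\begin{cor}
Let both spaces in \eqref{emb} be Besov spaces, with $p_1,q_1\le2<p_2<\infty$, $2\le q_2<\infty$ and $\delta=d/p_2$. Let $w(x)=(1+|x|^2)^{\delta/2}\log^\beta(2+|x|^2)$, $\beta\in\R$. Then
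\[
d_k({\rm id})\sim k^{-1/2}\Phi_k,\qquad
\Phi_k=(\log k)^{1/q_2}\Big(\sum_{0\le l\le\log k}(1+l)^{-\beta p_2}\Big)^{1/p_2}.
\]
\end{cor}

\begin{proof}
The block of indices with $j_i=j$ and $2^l\le1+|t_i|<2^{l+1}$ has size $\sim2^{(j+l)d}$. On it $\lambda_i\sim2^{-(j+l)d/p_2}(1+l)^{-\beta}$. So the $\ell_{p_2}$-norm of $\lambda$ on the block, or on any half of it, is $\sim(1+l)^{-\beta}$.

Put $n=d^{-1}\log_2k$, fix $1<a<b<p_2/2$, and let $\eps=ck^{-1/2}\Phi_k$ with $c>0$ fixed. For large $k$ the set $\{\lambda>\eps\}$ contains all blocks with $j+l\le bn$ and meets no block with $j+l>p_2n$. Also, blocks with $j\ge an$ have more than $2k$ elements. Hence $\|\lambda\one_{\{\lambda>\eps\}\setminus S}\|_{X_2}\sim\Phi_k$ for all $|S|\le k$, with constants independent of $c$. For the lower bound use the blocks with $an\le j\le(a+b)n/2$ and $l\le(b-a)n/2$. The condition defining $\eta_k$ is monotone in $\eps$. It holds for large $c$ and fails for small $c$, so Corollary \ref{sep} gives the result.
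\end{proof}

\subsection{Translates of a function}
We end with sets that need not be unconditional. Let $G$ be a compact metrizable abelian group with normalized Haar measure, and let $f$ belong to the complex space $L_q(G)$. Let $\mathcal O_f$ be the set of translates of $f$, and $\mu_f$ the distribution of a random translate. The convolution class $f*B_{L_1}$ has the same closed absolutely convex hull as $\mathcal O_f$, hence the same widths. Let $\sigma_k(f)_q$ be the error of best approximation of $f$ by linear combinations of $k$ characters. Clearly
\[
d_k^{\rm avg}(\mu_f,L_q)\le d_k(\mathcal O_f,L_q)\le\sigma_k(f)_q .
\]
This way of estimating widths goes back to Ismagilov \cite{Is}. It turns out to be sharp for each individual function.

\begin{theorem}\label{T7}
For $2\le q<\infty$ and every $f\in L_q(G)$,
\[
\sigma_{4k+m}(f)_q\le\big(1+8\sqrt{qk/m}\big)\,d_k^{\rm avg}(\mu_f,L_q).
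\]
\end{theorem}

\begin{proof}
Let $\eps>d_k^{\rm avg}(\mu_f,L_q)$. Translations form a group of symmetries, so Proposition \ref{sym} gives $f=f_0+z+4\eps Uh$ with $f_0\in E_0$, $\|z\|_q\le\eps$ and $\|h\|\le1$. The invariant space $E_0$ is spanned by at most $4k$ characters.

Let $u_\chi\in H$ represent the functional $h\mapsto\widehat{Uh}(\chi)$. As in the proof of Theorem \ref{T4}, the $u_\chi$ are orthogonal. The form $\|\cdot\|_{L_2}^2$ belongs to $\Q$, so $\sum_\chi\|u_\chi\|^2=\sum_j\|Uh_j\|_{L_2}^2\le k$. The inequalities of Bessel and Cauchy-Schwarz give $\sum_\chi|\widehat{Uh}(\chi)|\le\sqrt k$.

It remains to apply to $\varphi=4\eps Uh$ the estimate of Maurey \cite{Pis},
\begin{equation}\label{maurey}
\sigma_m(\varphi)_q\le2\sqrt{q/m}\,\sum_\chi|\widehat\varphi(\chi)| .
\end{equation}
To obtain it, write $\varphi=\E Z$, where $Z$ is a random multiple of a character with $|Z|=\sum|\widehat\varphi(\chi)|$. Then average $m$ independent copies of $Z$ and use symmetrization and Khintchine's inequality.
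\end{proof}

Let $F(x)=\prod_{l=1}^d(\frac12-x_l)$ on $\mathbb T^d=[0,1)^d$. Then $\mathbf W_1^1=F*B_{L_1}$ is the class of periodic functions with zero mean in each variable and mixed derivative bounded in $L_1$, up to equivalence of norms.

\begin{cor}
For $d\ge1$, $2<q<\infty$ and $k\ge2$ we have $d_k(\mathbf W_1^1,L_q)\sim k^{-1/2}(\log k)^d$.
\end{cor}

For $d=1$ this is the theorem of Malykhin \cite{Ma25}, and the trigonometric counterpart is due to Belinskii \cite{Be}. For $d\ge2$ we know of no earlier sharp lower bound for these widths.

\begin{proof}
By Theorem \ref{T7} it suffices to show that $\sigma_k(F)_q$ has this order. We have $\widehat F(\nu)=\prod_l(2\pi i\nu_l)^{-1}$ if no $\nu_l$ vanishes, and $\widehat F(\nu)=0$ otherwise. By the Hausdorff-Young inequality, the partial sum over $\max|\nu_l|\le k^q$ differs from $F$ by $O(1/k)$ in $L_q$. Applying \eqref{maurey} to it gives the upper bound.

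Let $P$ be a polynomial with spectrum $S$, $|S|\le k$. Let $\Gamma$ be the set of $\nu$ with $k^{1/d}\le\nu_l\le k^{q/(2d)}$ for all $l$, and put $y=\sum_{\nu\in\Gamma\setminus S}e^{2\pi i\nu\cdot x}$. The sum over $\Gamma$ is a product of modulated Dirichlet kernels and has $L_{q'}$-norm $O(\sqrt k)$. The omitted part has $L_2$-norm at most $\sqrt k$. Therefore
\[
\sqrt k\,\|F-P\|_q\succeq|\langle F-P,y\rangle|=(2\pi)^{-d}\sum_{\nu\in\Gamma\setminus S}\frac1{\nu_1\cdots\nu_d}\ge c(\log k)^d-1 .\qedhere
\]
\end{proof}

\begin{re}
In the scale $\ell_q$, Theorem \ref{T1} holds with constants independent of the dimension exactly when $2\le q<\infty$. Indeed, define $\rho_k$ by the family of all forms satisfying (Q1), and let $K=B_{\ell_2^N}$. Averaging over signs gives $\sum Q(e_i)\le\min(N,N^{2/q})$. Taking $V=0$ and $U$ a multiple of the identity, we get
\[
\rho_k(K,\ell_q^N)\le k^{-1/2}\min(N^{1/2},N^{1/q}).
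\]
Fix $C\in\N$. If $1\le q<2$ and $N=2Ck$, then $\rho_k$ is bounded, whereas $d_{Ck}=(Ck)^{1/q-1/2}$, see \cite{Pie}. If $q=\infty$, then $\rho_k\le k^{-1/2}$, whereas $d_{Ck}$ exceeds a positive absolute constant for large $N$, see \cite{GG}. In $\ell_\infty^N$, Theorems \ref{T1}--\ref{T3} still apply with $\tau$ of order $\sqrt{\log(N+1)}$.
\end{re}

\begin{re}
Our results determine the approximation numbers only where these coincide with $d_k$ or $c_k$, for example for operators on $\ell_1$ or into $\ell_\infty$. We leave open whether the approximation numbers of every operator $T:X\to Y$, with $X^*$ and $Y$ of type 2, are also given by a convex problem without logarithmic loss.
\end{re}

\end{document}
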